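\documentclass[final,3p,times]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\begin{frontmatter}

\title{Lebesgue and Mixed Estimates for Multilinear Multipliers of Bounded Variation along Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bilinear operator
\[
T_m(f_1,f_2)(x)=\int_{\R^2} m(\xi_1,\xi_2)\hat f_1(\xi_1)\hat f_2(\xi_2)e^{2\pi i x(\xi_1+\xi_2)}\,d\xi_1 d\xi_2
\]
satisfies
\[
\|T_m(f_1,f_2)\|_r\lesssim \|f_1\|_{p_1}\|f_2\|_{p_2},\qquad \frac1r=\frac1{p_1}+\frac1{p_2},
\]
whenever $m$ is bounded and has uniformly bounded $s$-variation on the horizontal, vertical and antidiagonal lines, where $1\le s<2$ and $s<p_1,p_2,r'<\infty$. Nothing else is assumed about the singularities of $m$. This is a bilinear form of the multiplier theorem of Coifman, Rubio de Francia and Semmes, and the conditions on the exponents are sharp up to endpoints. For every $n$ we also determine, up to endpoints, the mixed Lebesgue--Wiener estimates in the open Banach range for the corresponding class of $n$-linear symbols.
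\end{abstract}

\end{frontmatter}

\section{Introduction}

A bounded function $m$ on $\R^n$ defines the $n$-linear operator
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^n}m(\xi)\hat f_1(\xi_1)\cdots\hat f_n(\xi_n)e^{2\pi i x(\xi_1+\dots+\xi_n)}\,d\xi .
\]
For $n=1$ there is a criterion for boundedness that ignores where $m$ is singular. Symbols of bounded variation are $L^p$ multipliers for $1<p<\infty$, and Coifman, Rubio de Francia and Semmes \cite{CRS} showed that bounded $s$-variation suffices when also $|\frac1p-\frac12|<\frac1s$.

For $n=2$, symbols with jumps have been treated according to the geometry of the jump set. Lacey and Thiele \cite{LT1,LT2} handled half-planes, which give the bilinear Hilbert transform. Bounds uniform in the slope are due to Thiele, Grafakos and Li, and Uraltsev and Warchalski \cite{Th,GL1,Li,UW}. There are results for the parabola \cite{Mu}, for the disc in the local $L^2$ range \cite{GL2}, for the lacunary polygon \cite{DG}, for further special convex curves \cite{ST,Ci}, and for Lipschitz curves that avoid the degenerate directions \cite{CHL}. General convex sets were left open in \cite{ST}. On the negative side, Grafakos and Kalton \cite{GK} showed that the Marcinkiewicz condition does not imply bilinear estimates.

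For $n=3$ even a convex polyhedron can fail. The degenerate operator
\[
C_3^{-1,1,1}(f_1,f_2,f_3)(x)=\int_{\xi_1<\xi_2<\xi_3}\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)e^{2\pi i x(-\xi_1+\xi_2+\xi_3)}\,d\xi
\]
has no $L^p$ estimates, see \cite{MTT,Ke}. Kesler \cite{Ke} proved mixed estimates for it, in which $\|f_1\|_{p_1}$ is replaced by the Wiener norm $\|\hat f_1\|_{p_1'}$. He treated longer simplexes in the same paper and certain more general symbols in \cite{Ke2}.

We show that one-dimensional information on $m$ is enough for estimates of both kinds. Let $\|m\|_{V_s}$ be $\|m\|_\infty$ plus the largest $s$-variation of $m$ on a line parallel to one of the vectors $\be_i$ or $\be_i-\be_j$. Theorem \ref{BT} states that
\[
\|T_m(f_1,f_2)\|_r\lesssim\|m\|_{V_s}\|f_1\|_{p_1}\|f_2\|_{p_2}
\]
for $1\le s<2$ and $s<p_1,p_2,r'<\infty$. No mixed differences of $m$ are involved, and its level sets need not have finite perimeter. Theorem \ref{TT} states that, in the open Banach range, Kesler's trilinear estimate holds for every symbol with $\|m\|_{V_1}<\infty$. Both are cases of our main result, Theorem \ref{MT}, which treats all $n$ and $s$ and is sharp up to endpoints. We do not obtain estimates with $r\le1$. These hold for some of the special symbols above, but they fail already for $m=\one_{\{\xi_1+\dots+\xi_n>0\}}$.

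All of the time-frequency analysis we need is contained in the variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}. It supplies, at each point $x$, an analogue of the martingale structure of Christ and Kiselev \cite{CK}. Our task is to choose these structures so that their dependence on $x$ does not destroy orthogonality. The comparison of successive Riemann sums goes back to Young \cite{Yo}, and its combination with conditional expectations is familiar from stochastic integration, see \cite{Le,FZ}. The random walk used below is modeled on the background radiation of Gundy and Varopoulos \cite{GV}. For earlier links between variation norms and iterated Fourier integrals, see \cite{DMT}.

\section{Lebesgue and Mixed Estimates}

\subsection{Preliminaries}

Throughout, $d=n+1$, $\sigma(\xi)=\xi_1+\dots+\xi_d$, and $\Gamma=\{\xi\in\R^d:\sigma(\xi)=0\}$. We regard $m$ as a function on $\Gamma$ through the first $n$ coordinates. The directions above then become $\be_i-\be_j$, $1\le i<j\le d$. We write $f_\omega=f*\check\one_\omega$ for an interval $\omega$, and
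\[
\Lambda_m=\int_\R T_m(f_1,\dots,f_n)f_d\,dx .
\]

We begin with a model computation for $n=2$, which serves only as motivation. Suppose that repeated splitting in two divides the spectrum of $f_j$ into $2^k$ intervals $\omega$ with $\|(f_j)_\omega\|_{p_j}\le2^{-k\theta_j}$, where $\sum_j1/p_j=1$. The corresponding $O(2^k)$ lines cut $\Gamma$ into polygons. Let $m_k$ be constant on each polygon and equal to $m$ at one of its corners. Each value of $m_{k+1}-m_k$ is a sum of $O(1)$ increments of $m$ along edges, and each line carries $O(2^k)$ edges. H\"older's inequality therefore gives
\[
|\Lambda_{m_{k+1}}-\Lambda_{m_k}|\lesssim 2^k\,2^{k(1-1/s)}\,2^{-k(\theta_1+\theta_2+\theta_3)} .
\]
This is summable if $s<2$ and each $\theta_j$ is near $1/2$.

For $L^p$ functions, partitions of this quality exist only if they are allowed to depend on $x$. But then the products $\prod_j(f_j)_{\omega_j}$ for which $\prod_j\omega_j$ misses $\Gamma$ no longer integrate to zero. We restore their cancellation by choosing a cut of frequency scale $2^l$ from a blurred copy of $x$, accurate only to about $2^{-l}$.

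\begin{definition}
For $1\le s<\infty$ and measurable $m:\R^n\to\mathbb C$,
\[
\|m\|_{V_s}=\|m\|_\infty+\sup\Big\|\Big(\sum_i|m(\cdot+t_iv)-m(\cdot+t_{i-1}v)|^s\Big)^{1/s}\Big\|_\infty .
\]
The supremum is over all finite increasing sequences $(t_i)$ and all $v$ of the form $\be_i$ or $\be_i-\be_j$.
\end{definition}

\begin{definition}
For $2<p<\infty$, the Wiener space $W_p$ consists of the $f\in L^p(\R)$ for which $\|f\|_{W_p}=\|\hat f\|_{p'}$ is finite.
\end{definition}

\begin{definition}
For $\hat f\in L^1(\R)$, an interval $\omega$ and $1\le\rho<\infty$,
\[
\mathcal V_\rho f(\omega;x)=\sup\Big(\sum_i|f_{\omega_i}(x)|^\rho\Big)^{1/\rho},
\]
where the supremum is over finite families of disjoint intervals $\omega_i\subset\omega$. We write $\mathcal V_\rho f(x)=\mathcal V_\rho f(\R;x)$.
\end{definition}

This quantity is at most $\int_\omega|\hat f|$, and it is continuous in $x$ and in the endpoints of $\omega$. It is subadditive over adjacent intervals, and its $\rho$-th power is superadditive. We use the following two results.

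\begin{theorem}[\cite{OSTTW}]\label{VC}
If $1<p<\infty$ and $\max\{2,p'\}<\rho<\infty$, then $\|\mathcal V_\rho f\|_p\lesssim_{p,\rho}\|f\|_p$.
\end{theorem}

\begin{theorem}[Variational Menshov--Paley--Zygmund theorem, \cite{OSTTW}]\label{MPZ}
If $2<p<\infty$ and $p'<\rho<\infty$, then $\|\mathcal V_\rho f\|_p\lesssim_{p,\rho}\|\hat f\|_{p'}$.
\end{theorem}

Functions with $\hat f\in C_c^\infty(\R)$ are dense in all the spaces considered, and all estimates are proved for such functions.

\subsection{Statement and Proof of the Estimates}

\begin{theorem}\label{KT}
Let $n\ge1$, $1\le s<\infty$, $1<p_j<\infty$ and $1\le\rho_j<\infty$, with
\[
\sum_{j=1}^d\frac1{p_j}=1,\qquad \sum_{j=1}^d\frac1{\rho_j}>n-\frac1s .
\]
Then, with a constant depending only on these exponents,
\[
|\Lambda_m|\lesssim\|m\|_{V_s}\prod_{j=1}^d\|\mathcal V_{\rho_j}f_j\|_{p_j}.
\]
\end{theorem}

\begin{proof}
Write $V_j=\mathcal V_{\rho_j}f_j$, $\theta_j=1/\rho_j$, $\Theta=\sum_j\theta_j$ and $\gamma=n-1/s$. Normalize $\|m\|_{V_s}=\|V_j\|_{p_j}=1$. After convolving $m$ with a smooth approximate identity, we may assume that $m$ is Lipschitz, that $|m|\le1$, and that its $s$-variation is at most $1$ on every line of $\Gamma$ parallel to some $\be_i-\be_j$.

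Fix a power of two $B$ such that each $\hat f_j$ is supported in $[-B/2,B/2]$. For a bounded function $M$ on $(-B,B)^d$, set
\[
F_M(x)=\int M(\xi)\prod_{j=1}^d\hat f_j(\xi_j)\,e^{2\pi ix\sigma(\xi)}\,d\xi .
\]
If $M$ is the indicator of a box $\prod_j\omega_j$, then $F_M=\prod_j(f_j)_{\omega_j}$.

\medskip
STEP 1: \emph{A random walk ending at $x$.}
Let $\varphi$ be a Schwartz probability density with $\hat\varphi$ supported in $(-\frac1{12d},\frac1{12d})$. Let $(u_l)_{l\in\Z}$ be independent variables with density $\varphi$ on a probability space $(\Omega,\mathbb P)$. We work on $\R\times\Omega$ with the measure $dx\,d\mathbb P$, and $\E$ denotes the integral for this measure. Define
\[
y_l=\sum_{i\ge0}2^{-i}u_{l+i},\qquad x_l=x+2^{-l}y_l,
\]
and let $\F_l$ be generated by the $x_i$ with $i\le l$. Equivalently, $\F_l$ is generated by $x_l$ and the $u_i$ with $i<l$.

The variables $y_l$ have a common Schwartz density $\psi$, and $\hat\psi$ vanishes wherever $\hat\varphi$ does. By translation invariance, the measure is also a product in the coordinates $(x_l,(u_i))$. Hence $y_l$ is independent of $\F_l$, and
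\[
\E[h(x)\mid\F_l]=\int h(x_l-2^{-l}y)\psi(y)\,dy .
\]
With $\mathcal M$ denoting the Hardy--Littlewood maximal operator, it follows that
\begin{gather}
\E[e^{2\pi ixt}\mid\F_l]=0\qquad\text{if }2^l\le12d|t|,\label{zero}\\
\E[\,|h(x)|\mid\F_l]\lesssim(1+|y_l|)\,\mathcal Mh(x).\label{max}
\end{gather}

\medskip
STEP 2: \emph{Nets and sampled symbols.}
A \emph{net} is a finite set $Z\subset[-B,B]$ of rationals that contains $\pm B$ and whose points carry scales $\lambda(z)$. The points $\pm B$ have scale $0$, the other points have scales in $2^\Z$, and we require
\begin{equation}\label{sep}
|z-z'|\ge\max\{\lambda(z),\lambda(z')\}\qquad\text{for } z\ne z' .
\end{equation}
The \emph{gaps} of $Z$ are the open intervals between consecutive points. The net $\{\pm B\}$ is \emph{trivial}. A net depending on the point of $\R\times\Omega$ is \emph{adapted} if it is trivial off a set of finite measure and, for each $l$, its set of points of scale at most $2^l$ is $\F_l$-measurable.

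Put $\eta=1/(2d)$. We divide a gap $(z,z')$ of length $D$ into $O(1)$ \emph{cells}, each with a \emph{label}. The two end cells $(z,z+\eta D)$ and $(z'-\eta D,z')$ have labels $z$ and $z'$. The rest of the gap is divided into middle cells of length $\eta^2D$, labeled by their left endpoints. If $t$ lies in a cell with label $c$, then
\begin{equation}\label{lab}
|t-c|\le\operatorname{dist}(t,Z).
\end{equation}

A \emph{system} is a $d$-tuple $\mathbf Z=(Z_1,\dots,Z_d)$ of adapted nets. Let $\xi\in(-B,B)^d$ have irrational coordinates, and let $c_j$ be the label of the cell of $Z_j$ containing $\xi_j$. Put $c=(c_1,\dots,c_d)$ and $\tau=\sigma(c)$. Each of the $d$ points $c-\tau\be_j$ lies in $\Gamma$. We sample $m$ at the one that is reached by crossing the fewest net points.

Precisely, let $I_j$ be the closed interval with endpoints $c_j$ and $c_j-\tau$, let
\[
\kappa_{\mathbf Z}(\xi)=\min_j\#(Z_j\cap I_j),
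\]
and let $j_0$ be the least index attaining the minimum. Define
\[
M_{\mathbf Z}(\xi)=m(c-\tau\be_{j_0}),\qquad M^*_{\mathbf Z}(\xi)=m(c-\tau\be_d),\qquad
\Lambda(\mathbf Z)=\E\,F_{M_{\mathbf Z}}(x).
\]
The last integral converges. Its integrand is bounded, and it is $O(\prod_jV_j(x))$ where all the nets are trivial.

\medskip
STEP 3: \emph{Comparison of two systems.}
Call $\mathbf Z$ and $\mathbf Z'$ \emph{$A$-comparable} if, for each $j$, every gap of either of $Z_j,Z_j'$ contains at most $A$ points of the other. For such systems, call $\xi$ \emph{far} if
\[
\max\{\kappa_{\mathbf Z}(\xi),\kappa_{\mathbf Z'}(\xi)\}>2A+1,
\]
and \emph{near} otherwise. We claim that
\begin{equation}\label{cancel}
\E\,F_R(x)=0\qquad\text{for } R=\one_{\rm far}(M_{\mathbf Z}-M_{\mathbf Z'})\text{ and for } R=\one_{\rm far}(M_{\mathbf Z}-M^*_{\mathbf Z}).
\end{equation}

Fix $\xi$ and write $\sigma=\sigma(\xi)$. Let $\mathcal E$ be the event that, for every $j$, both $Z_j$ and $Z_j'$ have at least two points within distance $3|\sigma|$ of $\xi_j$. We first show that $\mathcal E$ holds whenever $\xi$ is far.

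By symmetry, suppose that $\kappa_{\mathbf Z}(\xi)>2A+1$. Then each $I_j$ contains at least two points of $Z_j$ and, by comparability, at least two points of $Z_j'$. In particular $\tau\ne0$. Suppose that $\xi_j-c_j$ and $\tau$ have opposite signs. Then $I_j$ runs from $c_j$ past $\xi_j$ to the end of the gap. If this gap has length $D$, we get $D\le|\tau|$ for an end cell and $\eta D\le|\tau|$ for a middle cell. In both cases $|\xi_j-c_j|\le\eta|\tau|$. Since $\sigma=\tau+\sum_j(\xi_j-c_j)$ and $d\eta=\frac12$,
\[
|\sigma|\ge\frac{|\tau|}2+\sum_{j:\,(\xi_j-c_j)\tau>0}|\xi_j-c_j| .
\]
Thus $\sigma\ne0$, $|\tau|\le2|\sigma|$, and $|\xi_j-c_j|\le|\sigma|$ for all $j$. So $I_j$ lies within $3|\sigma|$ of $\xi_j$, and $\mathcal E$ holds.

Now let $\sigma\neq0$ and choose $l$ with $6d|\sigma|<2^l\le12d|\sigma|$. By \eqref{sep}, if a net has two or more points within $6d|\sigma|$ of $\xi_j$, then all these points have scale at most $2^l$. Hence $\mathcal E\in\F_l$, and on $\mathcal E$ the parts of $Z_j$ and $Z'_j$ within $6d|\sigma|$ of $\xi_j$ are $\F_l$-measurable.

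On $\mathcal E$ these parts determine $R(\xi)$. Indeed, one endpoint of the gap containing $\xi_j$ lies within $3|\sigma|$ of $\xi_j$. Either the other endpoint lies within $6d|\sigma|$ of $\xi_j$, or $\xi_j$ belongs to the end cell at the first endpoint. So the labels are determined, for both systems. By \eqref{lab}, $|\xi_j-c_j|\le3|\sigma|$ and $|\tau|\le(3d+1)|\sigma|$. Thus $I_j$ lies within $(3d+4)|\sigma|\le6d|\sigma|$ of $\xi_j$, and the numbers $\#(Z_j\cap I_j)$ are determined too, again for both systems. As $R(\xi)=0$ off $\mathcal E$, we conclude that $R(\xi)$ is $\F_l$-measurable.

Let $R_0$ be the deterministic function to which $R$ reduces when all nets are trivial. Then $R-R_0$ vanishes off a fixed subset of $\R\times\Omega$ of finite measure, and \eqref{zero} gives
\[
\E\big[(R-R_0)(\xi)\,e^{2\pi ix\sigma(\xi)}\big]=0
\]
for almost every $\xi$. By Fubini's theorem, $\E F_{R-R_0}(x)=0$. Also $F_{R_0}$ is a finite combination of products $\prod_j(f_j)_{\omega_j}$ over boxes that miss $\Gamma$, so $\int F_{R_0}=0$. This proves \eqref{cancel}.

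We bound the near part pointwise. Let $N$ be the total number of points other than $\pm B$ in the two systems. Let $L_j$ consist of $\pm dB$ and the endpoints of all cells of $Z_j$ and $Z_j'$. On each box $Q=\prod_j\omega_j\subset(-B,B)^d$ formed by consecutive points of the $L_j$, the labels of both systems are constant. So $Q$ is entirely near or entirely far, and $M_{\mathbf Z}-M_{\mathbf Z'}=m(v_Q)-m(v_Q')$ on $Q$.

Each of the sample points $v_Q,v'_Q$ lies in $\Gamma\cap[-nB,nB]^d$ and has $n$ of its coordinates in the respective sets $L_j$. Every gap contains $O_A(1)$ points of $L_j$. So if $Q$ is near, then for each $j$ the $j$-th coordinates of $v_Q$ and $v'_Q$ are separated from $\omega_j$ by $O_A(1)$ points of $L_j$. Lemma \ref{L2} in the appendix and \eqref{cancel} now give
\begin{equation}\label{compare}
|\Lambda(\mathbf Z)-\Lambda(\mathbf Z')|\lesssim_A\E\Big[\one_{N\ge1}N^\gamma\prod_{j=1}^dS_j\Big],
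\qquad S_j=\max_{\omega\text{ a gap of }Z_j}V_j(\omega;x).
\end{equation}

\medskip
STEP 4: \emph{Construction of the nets.}
Set
\[
P=\max_jp_j,\qquad a_j=\frac P{p_j},\qquad g=\max_jV_j^{1/a_j},\qquad g_l=\E[g(x)\mid\F_l].
\]
Then $P\ge d\ge\Theta$, $a_j\ge1\ge\theta_j$ and $\sum_ja_j=P$. The function $g$ is bounded and continuous, and $\|g\|_P^P\le d$. Let $C_0=32\cdot2^P$. Fix a large integer $K$, and choose $h=2^{l_*}\in(K^{-2}/2,K^{-2}]$. Let $\mathcal G$ be the event $\{|x_{l_*}|\le2^K\}$.

We define systems $\mathbf Z^k$ for $k=K,K-1,\dots$ in turn. An open interval $\omega\subset(-B,B)$ is \emph{heavy at time $l$} for $Z_j^k$ if one of the following holds:

\begin{itemize}
\item[(H1)] $V_j(\omega;x_l)>2^{-ka_j}(1+2^kg_l)^{a_j-\theta_j}$;
\item[(H2)] $k<K$, and $\omega$ contains at least $C_0$ points of $Z_j^{k+1}$ of scale at most $2^l$;
\item[(H3)] $k=K$, $l=l_*$, and $\mathcal G$ occurs.
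\end{itemize}

These conditions are $\F_l$-measurable and pass to larger intervals. The threshold in (H1) equals $2^{-k\theta_j}(2^{-k}+g_l)^{a_j-\theta_j}$, so it decreases as $k$ increases.

To build $Z_j^k$, start from $\{\pm B\}$ and let $l$ increase until $2^l=B$. At time $l$, examine the points $z\in2^l\Z\cap(-B,B)$ from left to right. If $z$ has distance at least $2^l$ from the current net, let $\omega_z$ be the intersection of $(z-2^{l+3},z+2^{l+3})$ with the current gap containing $z$. If $\omega_z$ is heavy at time $l$, add $z$ to the net with scale $2^l$, and call $\omega_z$ its \emph{witness}.

Since $V_j(\omega;\cdot)\le|\omega|\|\hat f_j\|_\infty$, nothing is added before some deterministic time that is independent of $k\le K$. So the procedure is finite. It satisfies \eqref{sep} and the measurability condition for adapted nets. The bound \eqref{count} below shows that the nets are trivial off sets of finite measure. We need three further properties.

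\smallskip
(a) \emph{If an open interval $\omega\subset(-B,B)$ misses $Z_j^k$ and $2^{l+2}\le|\omega|<2^{l+3}$, then $\omega$ is not heavy at time $l$.}
Indeed, $\omega$ contains some $z\in2^l\Z$ at distance at least $2^l$ from its ends. Then $\omega\subset\omega_z$, and $z$ was not added.

\smallskip
(b) \emph{A point $t$ lies in at most $16$ witnesses of $Z_j^k$.}
Among the added points $z\ge t$ with $t\in\omega_z$, let $z_1$ be the first. All of these points lie in $[t,z_1]\subset[t,t+8\lambda(z_1))$, and they are $\lambda(z_1)$-separated. So there are at most $8$, and the same holds for $z\le t$.

\smallskip
(c) \emph{For $k<K$, the systems $\mathbf Z^k$ and $\mathbf Z^{k+1}$ are $(C_0+4)$-comparable.}
Consider a gap of $Z_j^k$ with length in $[2^{l+2},2^{l+3})$. By (a), it contains fewer than $C_0$ points of $Z_j^{k+1}$ of scale at most $2^l$. By \eqref{sep}, it contains at most $4$ of larger scale.

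Conversely, every witness $\omega_z$ of $Z_j^k$ contains a point of $Z_j^{k+1}$. This is clear under (H2). If $\omega_z$ satisfied (H1) and missed $Z_j^{k+1}$, then $z$ would have been added to $Z_j^{k+1}$, whose threshold is lower. So if $z$ lies in a gap of $Z_j^{k+1}$, then $\omega_z$ contains an endpoint of that gap. By (b), there are at most $32$ such $z$ for each gap.

\medskip
STEP 5: \emph{The number of points and the variation on the gaps.}
Set
\[
q=P-\frac{\Theta-\gamma}2,\qquad b=q-\gamma,\qquad G_k(x)=2^k\mathcal Mg(x).
\]
Then $1\le q<P$ and $b>P-\Theta\ge0$. For any fixed $\epsilon>0$, summing a geometric series gives
\begin{equation}\label{geom}
\sum_{k\in\Z}2^{-kP}\int_{G_k\ge\epsilon}G_k^q\,dx\lesssim_\epsilon\int(\mathcal Mg)^P\,dx\lesssim1 .
\end{equation}

Let $N^k$ be the number of points added to the nets of $\mathbf Z^k$. Let $U^k_l$ count those added at time $l$ whose witness satisfies (H1), and let $U^k=\sum_lU^k_l$. For a large constant $C$, the event
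\[
\mathcal A_l=\{g(x)\le4g_l,\ |y_l|\le C\}
\]
has conditional probability at least $1/2$ given $\F_l$. On $\mathcal A_l$, Lemma \ref{L1} in the appendix shows that each witness counted by $U^k_l$ satisfies
\[
V_j(\omega_z;x)\gtrsim2^{-ka_j}(1+2^kg(x))^{a_j-\theta_j}.
\]
By (b), the witnesses of $Z^k_j$ split into $16$ families of disjoint intervals, so $\sum_zV_j(\omega_z;x)^{\rho_j}\le16\,g(x)^{a_j\rho_j}$. Therefore
\[
\sum_lU^k_l\one_{\mathcal A_l}\lesssim\sum_j(2^kg(x))^{a_j\rho_j}(1+2^kg(x))^{1-a_j\rho_j}\lesssim G_k(x).
\]
The left side is an integer, so it vanishes unless $G_k\ge\epsilon$, for some fixed $\epsilon>0$. Also $U_l^k\le2\E[U_l^k\one_{\mathcal A_l}\mid\F_l]$. The dual form of Doob's maximal inequality states that $\|\sum_l\E[w_l\mid\F_l]\|_t\le t\|\sum_lw_l\|_t$ for $w_l\ge0$ and $1\le t<\infty$. Hence
\begin{equation}\label{U}
\|U^k\|_t\lesssim_t\|G_k\one_{G_k\ge\epsilon}\|_t .
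\end{equation}

By (b), the remaining points are controlled through
\[
N^k\le U^k+\frac{16}{C_0}N^{k+1}\quad(k<K),\qquad N^K\le U^K+\frac{2dB}h\one_{\mathcal G}.
\]
Take the norm $(\sum_{k\le K}2^{-kP}\E|\cdot|^q)^{1/q}$, at first over finitely many $k$. The term with $N^{k+1}$ is absorbed, because $16\cdot2^{P/q}/C_0\le\frac12$. The event $\mathcal G$ has measure $2^{K+1}$ and $P\ge2$, so the last term contributes $o(1)$ as $K\to\infty$. By \eqref{geom} and \eqref{U}, for all large $K$,
\begin{equation}\label{count}
\sum_{k\le K}2^{-kP}\E(N^k)^q\lesssim1 .
\end{equation}

Next let $S_j^k$ be the quantity in \eqref{compare} for $Z^k_j$, and put $H_k=2^{kP}\prod_jS_j^k$. We claim that for each fixed $x$ and each $t\ge1$,
\begin{equation}\label{size}
\Big(\int_\Omega H_k^t\,d\mathbb P\Big)^{1/t}\lesssim_t(1+G_k(x))^b .
\end{equation}

Write $G=G_k(x)$. By continuity and superadditivity, $[-B,B]$ can be divided into at most $2+G$ intervals, depending on $x$ but not on the variables $u_l$, on each of which
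\[
V_j(\,\cdot\,;x)\le V_j(x)(1+G)^{-\theta_j}\le2^{-ka_j}(1+G)^{a_j-\theta_j}.
\]
A gap of $Z_j^k$ is covered by two of these intervals together with a possibly empty union $\omega$ of consecutive ones whose interior lies in the gap. If $\omega$ is not empty, choose $l$ with $2^{l+2}\le|\omega|<2^{l+3}$. Lemma \ref{L1}, property (a) and \eqref{max} give
\[
V_j(\omega;x)\lesssim(1+|y_l|)V_j(\omega;x_l)\lesssim(1+|y_l|)^{1+a_j}\,2^{-ka_j}(1+G)^{a_j-\theta_j}.
\]

Here $l$ belongs to a set of $O((1+G)^2)$ integers determined by $x$. Let $Y$ be the maximum of $1+|y_l|$ over these integers, for all $j$. Then
\[
H_k\lesssim Y^{d+P}(1+G)^{P-\Theta}.
\]
Since $y_l$ has moments of all orders, $\int Y^t\,d\mathbb P\lesssim_t(1+G)^2$ for every $t$. By H\"older's inequality, each moment of $Y$ is thus bounded by an arbitrarily small power of $1+G$, up to a constant. As $b>P-\Theta$, this proves \eqref{size}.

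\medskip
STEP 6: \emph{Summation over $k$.}
Let $k<K$ and $N=N^k+N^{k+1}$. By (c), \eqref{compare} and Young's inequality with $q=\gamma+b$,
\[
|\Lambda(\mathbf Z^{k+1})-\Lambda(\mathbf Z^k)|\lesssim2^{-kP}\E\big[\one_{N\ge1}N^\gamma H_k\big]
\le2^{-kP}\E\big[N^q+\one_{N\ge1}H_k^{q/b}\big].
\]
Where $G_k<1$, the bound $S_j^k\le V_j\le g^{a_j}$ gives $H_k\le1$. Where $G_k\ge1$, we use \eqref{size}. Thus
\[
|\Lambda(\mathbf Z^{k+1})-\Lambda(\mathbf Z^k)|\lesssim2^{-kP}\Big(\E N^q+\int_{G_k\ge1}G_k^q\,dx\Big),
\]
and the sum over $k<K$ is $O(1)$ by \eqref{geom} and \eqref{count}.

Since $V_j$ is bounded, (H1) never holds once $k$ is sufficiently negative. From then on $N^k\le N^{k+1}/2$, and the $N^k$ are uniformly bounded. So $\mathbf Z^k$ is everywhere trivial for some $k$, and for this $k$ we have $|\Lambda(\mathbf Z^k)|\lesssim\int\prod_jV_j\le1$. We conclude that
\begin{equation}\label{top}
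|\Lambda(\mathbf Z^K)|\lesssim1
\end{equation}
for all large $K$, with a constant depending only on the exponents.

\medskip
STEP 7: \emph{The limit $K\to\infty$.}
It remains to show that $\Lambda(\mathbf Z^K)\to\Lambda_m$. In this step constants may depend on $m$ and the $f_j$. Write $\mathbf Z=\mathbf Z^K$ and $w=(1+|x|)^{-d}\one_{\mathcal G^c}$. Since $|x-x_{l_*}|\le2K^2|y_{l_*}|$, we have
\begin{equation}\label{tail}
\|w\|_t\lesssim_t2^{-K(d-1/t)},\qquad1\le t<\infty .
\end{equation}
On $\mathcal G$, all gaps are shorter than $4h$, by (a) and (H3). The symbol $M^*_{\mathbf Z}$ does not depend on $\xi_d$, and $m$ is Lipschitz. Hence
\[
|F_{M^*_{\mathbf Z}}(x)-T_m(f_1,\dots,f_n)(x)f_d(x)|\lesssim|f_d(x)|\,(h+\one_{\mathcal G^c}),
\]
and so $\E F_{M^*_{\mathbf Z}}(x)\to\Lambda_m$.

Now apply \eqref{cancel} with $\mathbf Z'=\mathbf Z$ and $A=0$. It shows that only boxes of cells with $\kappa_{\mathbf Z}\le1$ contribute to $\Lambda(\mathbf Z)-\E F_{M^*_{\mathbf Z}}(x)$. For such a box, the cells in the coordinates other than $j_0$ determine $c_{j_0}-\tau$, and this leaves $O(1)$ choices for the remaining cell. We have $\sum_\omega|(f_j)_\omega(x)|\le\|\hat f_j\|_1$ and, by integration by parts, $|(f_j)_\omega(x)|\lesssim(1+|x|)^{-1}$. Therefore
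\[
\sum_{\text{boxes with }\kappa_{\mathbf Z}\le1}\ \prod_j|(f_j)_{\omega_j}(x)|\lesssim\min\Big\{\frac1{1+|x|},\ \frac{(1+N^K)^n}{(1+|x|)^d}\Big\}.
\]

On $\mathcal G$, for large $K$, every such box that meets $[-B/2,B/2]^d$ has $|\tau|\le8h$, so that $|M_{\mathbf Z}-M^*_{\mathbf Z}|\lesssim h$. The contribution of $\mathcal G$ is thus at most a constant times
\[
h\,\E\big[\one_{\mathcal G}(1+|x|)^{-1}\big]\lesssim hK\le K^{-1}.
\]
Off $\mathcal G$ we have $N^K=U^K$, and $\|U^K\|_P\lesssim2^K$ by \eqref{U}. Let $1/t=1-n/P$. By \eqref{tail}, the contribution of $\mathcal G^c$ is at most a constant times
\[
\|w\|_1+\|U^K\|_P^n\|w\|_t\lesssim2^{-Kn}+2^{-Kn/P}.
\]
Both contributions tend to zero. So $\Lambda(\mathbf Z^K)\to\Lambda_m$, and \eqref{top} finishes the proof.
\end{proof}

For two inputs, Theorem \ref{KT} yields estimates in Lebesgue spaces alone.

\begin{theorem}\label{BT}
Let $1\le s<2$ and $1<p_1,p_2,r<\infty$, with $\frac1r=\frac1{p_1}+\frac1{p_2}$ and $\min\{p_1,p_2,r'\}>s$. Then
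\[
\|T_m(f_1,f_2)\|_r\lesssim_{p_1,p_2,s}\|m\|_{V_s}\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{theorem}

\begin{proof}
Put $p_3=r'$. At most one of $p_1,p_2,p_3$ is less than $2$. If none is, then $\sum_j\min\{\frac12,\frac1{p_j'}\}=\frac32$. If $p_i<2$, this sum equals $2-\frac1{p_i}$. In both cases it exceeds $2-\frac1s$. Choose $\rho_j$ slightly larger than $\max\{2,p_j'\}$, and apply Theorems \ref{KT} and \ref{VC} and duality.
\end{proof}

For example, suppose that a measurable set $E\subset\R^2$ meets each horizontal, vertical and antidiagonal line in at most $N$ intervals. Then $\|\one_E\|_{V_s}\lesssim N^{1/s}$, so for all $1<p_1,p_2,r<\infty$ related as above and all $\epsilon>0$,
\[
\|T_{\one_E}\|_{L^{p_1}\times L^{p_2}\to L^r}\lesssim_{p_1,p_2,\epsilon} N^{\max\{\frac12,\frac1{p_1},\frac1{p_2},\frac1{r'}\}+\epsilon}.
\]
The case $N=1$ includes every convex set.

More generally, let $\phi:\R\to\mathbb C$ have finite $s$-variation, and let $u:\R^2\to\R$ be measurable and have at most $N$ intervals of monotonicity on each such line. Then $\|\phi\circ u\|_{V_s}\lesssim_\phi N^{1/s}$. So Theorem \ref{BT} applies to $\phi\circ u$, uniformly over all convex functions $u$ and over all polynomials $u$ of a given degree.

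For three inputs and $s=1$, one Wiener norm is enough.

\begin{theorem}\label{TT}
Let $2<p_1<\infty$ and $1<p_2,p_3,r<\infty$, with $\frac1r=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}$. Then
\[
\|T_m(f_1,f_2,f_3)\|_r\lesssim_{p_1,p_2,p_3}\|m\|_{V_1}\|\hat f_1\|_{p_1'}\|f_2\|_{p_2}\|f_3\|_{p_3}.
\]
\end{theorem}

\begin{proof}
Put $p_4=r'$ and consider $\frac1{p_1'}+\sum_{j=2}^4\min\{\frac12,\frac1{p_j'}\}$. This equals $\frac52-\frac1{p_1}$ if $p_2,p_3,p_4\ge2$, and it equals $3-\frac1{p_1}-\frac1{p_i}$ if $p_i<2$. In both cases it exceeds $2$. Apply Theorem \ref{KT}, using Theorem \ref{MPZ} for $f_1$ and Theorem \ref{VC} for the other functions.
\end{proof}

Up to a reflection of $f_1$, the operator $C_3^{-1,1,1}$ has the symbol $\one_{\{-\xi_1<\xi_2<\xi_3\}}$. Theorem \ref{TT} applies with a single constant to this symbol, to the ball, and to the indicator of any other convex set in $\R^3$. The general statement is as follows.

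\begin{definition}
For a Lebesgue or Wiener space $X$, define
\[
\theta(L^p)=\min\Big\{\frac12,\frac1{p'}\Big\}\quad(1<p<\infty),\qquad\theta(W_p)=\frac1{p'}\quad(2<p<\infty).
\]
\end{definition}

\begin{theorem}[Main Theorem]\label{MT}
Fix $n\ge1$ and $1\le s<\infty$. For $1\le j\le n$, let $X^j$ be either $L^{p_j}$ with $1<p_j<\infty$ or $W_{p_j}$ with $2<p_j<\infty$. Assume $\frac1r=\sum_{j=1}^n\frac1{p_j}<1$, and put $X^{n+1}=L^{r'}$. Then the estimate
\begin{equation}\label{main}
\|T_m(f_1,\dots,f_n)\|_r\lesssim\|m\|_{V_s}\prod_{j=1}^n\|f_j\|_{X^j}
\end{equation}

1) holds if $\sum_{j=1}^{n+1}\theta(X^j)>n-\frac1s$,

2) fails if $\sum_{j=1}^{n+1}\theta(X^j)<n-\frac1s$.
\end{theorem}

\begin{proof}
For 1), choose $1/\rho_j$ slightly less than $\theta(X^j)$ and combine Theorems \ref{VC}, \ref{MPZ} and \ref{KT}.

For 2), fix $\phi\neq0$ with $\hat\phi$ smooth, even, nonnegative and supported in $(-\frac1{4d},\frac1{4d})$. For a large integer $N$ and $1\le j\le d$, let
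\[
f_j(x)=\phi(x)\sum_{|k|\le N}\epsilon_{j,k}e^{2\pi ikx},\qquad\epsilon_{j,k}\in\{\pm1\}.
\]
If $X^j=L^p$ with $p\ge2$, Khintchine's inequality provides signs with $\|f_j\|_p\lesssim N^{1/2}$. In the other cases take all signs equal to $1$. Then $\|f_j\|_{X^j}\lesssim N^{\theta(X^j)}$ for every $j$.

Let $\epsilon_j(t)=\epsilon_{j,k}$ for $t\in[k-\frac12,k+\frac12)$ and $|k|\le N$, and let $\epsilon_j(t)=0$ otherwise. Define $m(\xi)=\prod_{j=1}^d\epsilon_j(\xi_j)$ on $\Gamma$. This symbol has $O(N)$ jumps on each line, so $\|m\|_{V_s}\lesssim N^{1/s}$. The signs cancel in the form, and
\[
\Lambda_m=\#\big(\Z^d\cap[-N,N]^d\cap\Gamma\big)\int\phi^d\,dx\gtrsim N^n .
\]
So \eqref{main} forces $n\le\frac1s+\sum_j\theta(X^j)$.
\end{proof}

For $n=1$ and Lebesgue spaces, the condition in 1) is the condition $|\frac1p-\frac12|<\frac1s$ of \cite{CRS}. For $n=2$, part 2) shows that Theorem \ref{BT} fails if $s>2$ or if $\min\{p_1,p_2,r'\}<s$.

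We do not decide the case of equality in general, but it cannot always be included. For $n=3$, $s=1$ and Lebesgue spaces with $p_1,p_2,p_3,r'\ge2$, both sides equal $2$, and $C_3^{-1,1,1}$ violates \eqref{main}.

\appendix

\section{Two Lemmas on Variation}

The first lemma says that the variation over a frequency interval $\omega$ is essentially constant at the spatial scale $1/|\omega|$. The second sums the increments of a symbol over an arrangement of hyperplanes.

\begin{lemma}\label{L1}
Let $\hat f\in L^1(\R)$, let $1\le\rho<\infty$, and let $\omega$ be a bounded interval. For all $x,y\in\R$,
\[
\mathcal V_\rho f(\omega;y)\le(1+2\pi|\omega||x-y|)\,\mathcal V_\rho f(\omega;x).
\]
\end{lemma}

\begin{proof}
Let $\omega=(\alpha,\beta)$ and $E(t)=e^{2\pi i(y-x)t}$. Writing $E(\xi)=E(\alpha)+\int_\alpha^\xi E'(t)\,dt$, we get for every interval $I\subset\omega$
\[
f_I(y)=E(\alpha)f_I(x)+\int_\alpha^\beta E'(t)f_{I\cap(t,\beta)}(x)\,dt .
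\]
Take the $\ell^\rho$ norm over a family of disjoint intervals $I$ and apply Minkowski's inequality.
\end{proof}

\begin{lemma}\label{L2}
Let $m:\Gamma\to\mathbb C$ have $s$-variation at most $1$ on every line parallel to some $\be_i-\be_j$. Let $L_1,\dots,L_d\subset\R$ have at most $N$ points each. Let $\mathcal Q$ be a family of distinct boxes $Q=\prod_j\omega_j$, where $\omega_j$ is an interval between consecutive points of $L_j$. Let $Q^*$ be the closed box obtained by adjoining to each $\omega_j$ the $A$ nearest such intervals on either side, as far as they exist. For $Q\in\mathcal Q$, let $v_Q,v_Q'\in\Gamma\cap Q^*$ each have at least $n$ coordinates in the respective sets $L_j$. Then
\[
\sum_{Q\in\mathcal Q}|m(v_Q)-m(v_Q')|\lesssim_{n,A}N^{n-1/s}.
\]
\end{lemma}

\begin{proof}
Consider all closed boxes formed by consecutive points of the $L_j$. Their intersections with $\Gamma$, together with the faces of these intersections, form a complex of convex polytopes. The points $v_Q$ and $v_Q'$ are vertices of this complex.

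Each edge lies on a line of $\Gamma$ on which $n-1$ coordinates take fixed values in the respective $L_j$. There are $O(N^{n-1})$ such lines. Each is parallel to some $\be_i-\be_j$ and carries at most $2N$ edges, with disjoint interiors. By H\"older's inequality on each line,
\[
\sum_{\text{edges }[v,v']}|m(v)-m(v')|\lesssim N^{n-1}N^{1-1/s}.
\]

The set $\Gamma\cap Q^*$ is convex and is a union of polytopes of the complex. Hence $v_Q$ and $v_Q'$ are joined by a path of distinct edges inside $Q^*$. A given edge lies in $Q^*$ for at most $(2A+2)^d$ boxes $Q$. Summing along these paths proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CHL} J. Chen, M. Hsu, F. Y.-H. Lin, A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities, preprint.

\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.

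\bibitem{Ci} V. Ciccone, A note on bilinear multipliers with convex singularities, arXiv:2505.04517.

\bibitem{CRS} R. Coifman, J. L. Rubio de Francia, S. Semmes, Multiplicateurs de Fourier de $L^p(\R)$ et estimations quadratiques, C. R. Acad. Sci. Paris S\'er. I Math. 306 (1988), 351--354.

\bibitem{DG} C. Demeter, S. Z. Gautam, Bilinear Fourier restriction theorems, arXiv:1201.2724.

\bibitem{DMT} Y. Do, C. Muscalu, C. Thiele, Variational estimates for the bilinear iterated Fourier integral, J. Funct. Anal. 272 (2017), 2176--2233.

\bibitem{FZ} P. Friz, P. Zorin-Kranich, Rough semimartingales and $p$-variation estimates for martingale transforms, Ann. Probab. 51 (2023), 397--441.

\bibitem{GK} L. Grafakos, N. Kalton, The Marcinkiewicz multiplier condition for bilinear operators, Studia Math. 146 (2001), 115--156.

\bibitem{GL1} L. Grafakos, X. Li, Uniform bounds for the bilinear Hilbert transforms, I, Ann. of Math. 159 (2004), 889--933.

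\bibitem{GL2} L. Grafakos, X. Li, The disc as a bilinear multiplier, Amer. J. Math. 128 (2006), 91--119.

\bibitem{GV} R. Gundy, N. Varopoulos, Les transformations de Riesz et les int\'egrales stochastiques, C. R. Acad. Sci. Paris S\'er. A 289 (1979), 13--16.

\bibitem{Ke} R. Kesler, Mixed estimates for degenerate multi-linear operators associated to simplexes, J. Math. Anal. Appl. 424 (2015), 344--360.

\bibitem{Ke2} R. Kesler, Generic multilinear multipliers associated to degenerate simplexes, arXiv:1609.05946.

\bibitem{LT1} M. Lacey, C. Thiele, $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$, Ann. of Math. 146 (1997), 693--724.

\bibitem{LT2} M. Lacey, C. Thiele, On Calder\'on's conjecture, Ann. of Math. 149 (1999), 475--496.

\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, Electron. J. Probab. 25 (2020), paper no. 38.

\bibitem{Li} X. Li, Uniform bounds for the bilinear Hilbert transforms, II, Rev. Mat. Iberoam. 22 (2006), 1069--1126.

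\bibitem{Mu} C. Muscalu, $L^p$ estimates for multilinear operators given by singular symbols, Ph.D. thesis, Brown University, 2000.

\bibitem{MTT} C. Muscalu, T. Tao, C. Thiele, A counterexample to a multilinear endpoint question of Christ and Kiselev, Math. Res. Lett. 10 (2003), 237--246.

\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele, J. Wright, A variation norm Carleson theorem, J. Eur. Math. Soc. 14 (2012), 421--464.

\bibitem{ST} O. Saari, C. Thiele, Paraproducts for bilinear multipliers associated with convex sets, arXiv:2102.10305.

\bibitem{Th} C. Thiele, A uniform estimate, Ann. of Math. 156 (2002), 519--563.

\bibitem{UW} G. Uraltsev, M. Warchalski, The full range of uniform bounds for the bilinear Hilbert transform, arXiv:2205.09851.

\bibitem{Yo} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, Acta Math. 67 (1936), 251--282.

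\end{thebibliography}

\end{document}
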